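\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\ov}{\overline}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Unirationality of del Pezzo surfaces of degree 1]{Unirationality of del Pezzo surfaces of degree 1 with nontrivial Brauer group over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a del Pezzo surface of degree 1 over a finite field is unirational whenever its Brauer group is nontrivial. There is no restriction on the size or the characteristic of the field. This settles the unirationality problem for 21 of the 30 types of Picard rank one, and hence for 103 of the 112 types in total. We obtain analogous results over $p$-adic fields and over function fields of complex curves.
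\end{abstract}

\maketitle

\section{Introduction}

A surface $X$ over a field $k$ is \textbf{unirational} if there is a dominant rational map $\PP^2\dashrightarrow X$ defined over $k$. Every del Pezzo surface becomes rational over an algebraic closure, but the minimal ones of degree at most 4 are not rational over their ground field \cite{Isk}. For these surfaces one asks for unirationality instead.

Let $X$ be a del Pezzo surface of degree 1 over $\F_q$. The orthogonal complement of $K_X$ in the geometric Picard group is a root lattice of type $E_8$, on which Frobenius acts as an element $w$ of the Weyl group $W(E_8)$. The conjugacy class of $w$ is the \textbf{type} of $X$. There are 112 types. It is now known which of them occur over a given field, and we study the following question about the resulting surfaces.

\medskip
\textbf{The unirationality problem for del Pezzo surfaces over finite fields.} \textit{For which types is every del Pezzo surface of that type, over every finite field, unirational?}

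\subsection{Existing literature}
Trip \cite{Trip} studied the existence of the seven minimal types of degree 1 that carry a conic bundle, and Karras \cite{Kar1,Kar2} determined the fields of existence of all 112 types.

Del Pezzo surfaces of degree at least 2 over finite fields are unirational. This is the outcome of work of Manin \cite{Man}, Koll\'ar \cite{Kol02}, Knecht \cite{Kne}, Salgado, Testa and V\'arilly-Alvarado \cite{STVA}, and Festi and van Luijk \cite{FvL}. Surfaces of degree 1 and Picard rank at least 2 are unirational as well; see Koll\'ar and Mella \cite{KM} and Lemma \ref{lem:rank2} below. They account for 82 types.

The other 30 types have Picard rank one. The first unirational del Pezzo surfaces of degree 1 and Picard rank one were found by Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP}. They construct examples over $\Q$, $\F_5$ and $\CC(t)$ from Jacobians of anticanonical pencils on del Pezzo surfaces of higher degree, and they prove that all real del Pezzo surfaces of degree 1 are unirational. Massarenti \cite{Mas} uses an inverse of this construction, for pencils on surfaces of degree 2, to give a unirationality criterion for threefolds.

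\subsection{Our contribution}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $q$ be any prime power, and let $X$ be a del Pezzo surface of degree 1 over $\F_q$. If $\Br(X)\neq0$, then $X$ is unirational.
\end{theorem}

The hypothesis depends only on the type, so the theorem can be restated as follows.

\begin{corollary}\label{cor:types}
Let $X$ be a del Pezzo surface of degree 1 over a finite field. If its type is one of the 103 types not listed in Table \ref{tab:nine}, then $X$ is unirational.
\end{corollary}

\begin{table}[h]
\centering
\begin{tabular}{l|c|c}
Type & Characteristic polynomial of $w$ & $e$\\
\hline
$E_8$ & $\Phi_{30}$ & 6\\
$E_8(a_1)$ & $\Phi_{24}$ & 3\\
$E_8(a_2)$ & $\Phi_{20}$ & 4\\
$E_8(a_3)$ & $\Phi_{12}^2$ & 3\\
$E_8(a_4)$ & $\Phi_{18}\Phi_6$ & 2\\
$E_8(a_5)$ & $\Phi_{15}$ & 3\\
$E_8(a_6)$ & $\Phi_{10}^2$ & 2\\
$E_8(a_7)$ & $\Phi_{12}\Phi_6^2$ & 2\\
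$E_8(a_8)$ & $\Phi_6^4$ & 2
\end{tabular}
\medskip
\caption{The types with Picard rank one and trivial Brauer group, in the notation of \cite{Car}. Here $\Phi_m$ is the $m$-th cyclotomic polynomial. A surface of the given type becomes unirational over $\F_{q^e}$.}
\label{tab:nine}
\end{table}

We do not solve the problem for the nine types in the table. In \S\ref{sec:nine} we explain why our method does not reach them. The method does apply over several other fields.

\begin{theorem}\label{thm:other}
Let $X$ be a del Pezzo surface of degree 1 over a perfect field $k$. Then $X$ is unirational in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $k$ is a finite extension of $\Q_p$, and $X$ has good reduction of a type not listed in Table \ref{tab:nine}.
\item $k$ is the function field of a complex curve, and $\Br(X)\neq0$.
\item $\Br(X)/\Br(k)$ has an element of order 5.
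\end{enumerate}
\end{theorem}

By (ii), a complex threefold fibered over $\PP^1$ in del Pezzo surfaces of degree 1 is unirational if its generic fiber has nontrivial Brauer group.

\subsection{Methods in relation to the literature}
Blowing up the anticanonical base point of $X$ gives an elliptic surface $J$. A genus one fibration dominates its Jacobian, so it suffices to find a unirational torsor under $J$. This idea is due to \cite{CLOP}, where it is traced back to Dolgachev and Gross \cite{DG}. In the real case, \cite[Section 5]{CLOP} obtains such a torsor by twisting $J$ by the translation attached to a root. Lemma \ref{lem:root} is the same construction over a finite field.

We twist by an arbitrary cocycle with values in the Mordell--Weil group. The classes of these cocycles are the elements of $\Br(X)/\Br(k)$. We show that a nontrivial twist either contracts to a del Pezzo surface of degree at least 2, or is a minimal conic bundle with eight singular fibers. The second case lies outside the range of \cite{KM}, which treats at most seven singular fibers. We handle it by multiplying a conic in the group law of the genus one fibration, until it becomes a rational multisection of the conic bundle. Transporting rational curves by such multiplication maps is familiar from the work of Bogomolov and Tschinkel \cite{BT} on elliptic K3 surfaces.

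\subsection{Organization of the paper}
Section \ref{sec:background} collects the results that we use. In Section \ref{sec:twists} we construct the twists and divide them into two cases. Section \ref{sec:conic} treats the conic bundle case. We prove Theorem \ref{thm:main} and Corollary \ref{cor:types} in Section \ref{sec:finite}, and Theorem \ref{thm:other} in Section \ref{sec:other}.

\section{Background}\label{sec:background}

Throughout, $k$ is a perfect field with algebraic closure $\ov k$, and $\Gamma=\Gal(\ov k/k)$. A bar denotes base change to $\ov k$. Surfaces are smooth, projective and geometrically integral.

\subsection{Minimal surfaces and unirationality}
A surface is \textbf{minimal} if it has no nonempty $\Gamma$-stable set of pairwise disjoint $(-1)$-curves. By a \textbf{conic bundle} we mean a morphism $\pi\colon Y\to B$ from a surface onto a smooth curve of genus 0, whose generic fiber is a smooth conic and whose singular geometric fibers consist of two $(-1)$-curves meeting transversally in one point. It has $8-K_Y^2$ singular geometric fibers.

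\begin{theorem}[{\cite[Theorems 1 and 5]{Isk}}]\label{thm:isk}
A minimal geometrically rational surface is either a del Pezzo surface of Picard rank 1, or a conic bundle of Picard rank 2. A minimal del Pezzo surface of degree 1 and Picard rank 2 has two distinct conic bundle structures.
\end{theorem}

\begin{theorem}\label{thm:known}
Let $Z$ be a del Pezzo surface of degree $d\geq2$ over $k$. Then $Z$ is unirational if one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $k$ is finite \cite{Man,Kol02,Kne,STVA,FvL};
\item $Z(k)$ is Zariski dense \cite[Theorem 29.4]{Man}, \cite[Corollary 3.3]{STVA};
\item $d=5$ \cite{SD}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:enriques}
Let $\pi\colon Y\to B$ be a conic bundle. If there is a $k$-morphism $\PP^1\to Y$ whose composition with $\pi$ is nonconstant, then $Y$ is unirational.
\end{lemma}

\begin{proof}
The generic fiber of $Y\times_B\PP^1\to\PP^1$ is a smooth conic with a rational point. Its function field is therefore purely transcendental over $k$, and it contains $k(Y)$.
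\end{proof}

\subsection{The Brauer group}
From now on, $X$ is a del Pezzo surface of degree 1 over $k$, and $\Lambda=K_X^\perp\subset\Pic(\ov X)$. This is a negative definite lattice of type $E_8$. Its \textbf{roots} are the classes of square $-2$.

We have $\Pic(\ov X)=\Z K_X\oplus\Lambda$ and $\Br(\ov X)=0$. The base point $O$ of $|-K_X|$ is a rational point, so the Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:br}
\Br(X)/\Br(k)\cong H^1(k,\Lambda).
\end{equation}
This is a finite group.

Suppose that $k$ is finite, and let $\chi_w$ be the characteristic polynomial of $w$ on $\Lambda$. Then $\Br(k)=0$, and $H^1(k,\Lambda)$ is the torsion subgroup of $\Lambda/(w-1)\Lambda$. The surface $X$ has Picard rank one if and only if $\chi_w(1)\neq0$, and in that case
\begin{equation}\label{eq:order}
\#\Br(X)=\chi_w(1).
\end{equation}

\subsection{The elliptic surface}
Let $J$ be the blow-up of $X$ in $O$, with exceptional curve $\sigma_0$. The anticanonical pencil defines a morphism $f\colon J\to\PP^1$ with fiber class $F=-K_J$ and section $\sigma_0$. Let $E$ be its generic fiber, with origin $\sigma_0$, and put $K=\ov k(t)=\ov k(\PP^1)$. Pullback of divisor classes identifies $\Lambda$ with $F^\perp/\Z F$. The following facts are standard \cite{SS}.

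\begin{lemma}\label{lem:mw}
\begin{enumerate}[label=(\alph*)]
\item All geometric fibers of $f$ are integral.
\item $E$ is an elliptic curve, and $E(K)\cong\Lambda$ as $\Gamma$-modules.
\item The $(-1)$-curves on $\ov J$ are the sections of $f$. If $\sigma_\lambda$ is the section corresponding to $\lambda\in\Lambda$, then $\sigma_\lambda$ and $\sigma_{\lambda'}$ are disjoint if and only if $\lambda-\lambda'$ is a root.
\end{enumerate}
\end{lemma}

\begin{proof}
An anticanonical curve on $\ov X$ has degree 1 with respect to the ample class $-K_X$. This gives (a). It follows that restriction identifies $F^\perp/\Z F$ with $\Pic^0(E_K)$. If the regular curve $E_K$ were not smooth, then $f$ would be quasi-elliptic and this group would be killed by the characteristic. This proves (b).

Since $F=-K_J$, adjunction shows that the $(-1)$-curves are the sections. The class $\sigma_\lambda-\sigma_{\lambda'}\in F^\perp$ has image $\lambda-\lambda'$, so $(\lambda-\lambda')^2=-2-2\,\sigma_\lambda\cdot\sigma_{\lambda'}$.
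\end{proof}

As $f$ is relatively minimal, translation by $\lambda\in\Lambda$ extends to an automorphism of $\ov J$. It acts trivially on $F^\perp/\Z F$. By (a), the canonical height of $\lambda\in E(K)$ is a fixed positive multiple of $-\lambda^2$.

We include the known case of higher Picard rank, with a proof that is valid in every characteristic.

\begin{lemma}\label{lem:rank2}
Suppose that $X$ has Picard rank at least 2, and that $k$ is finite or $X(k)$ is Zariski dense. Then $X$ is unirational.
\end{lemma}

\begin{proof}
If $X$ is not minimal, it contracts to a del Pezzo surface of degree at least 2, and Theorem \ref{thm:known} applies.

If $X$ is minimal, it has two distinct conic bundle structures $\pi_1,\pi_2$. No $(-1)$-curve passes through $O$, because its strict transform would be a proper component of a fiber of $f$. Hence the fiber of $\pi_1$ through $O$ is a smooth conic with a rational point. It is not contracted by $\pi_2$, so Lemma \ref{lem:enriques} applies to $\pi_2$.
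\end{proof}

\section{Twists of the elliptic surface}\label{sec:twists}

\subsection{Construction}
Let $z=(z_g)_{g\in\Gamma}$ be a continuous cocycle with values in $\Lambda$, so that $z_{gh}=z_g+gz_h$. Composing the Galois action on $\ov J$ with translations gives a new semilinear action
\[
g*y=g(y)+z_g.
\]
Since $\ov J$ is projective, this action descends it to a surface $Y_z$ over $k$. The morphism $f$ descends to $f\colon Y_z\to\PP^1$.

We identify $\ov Y_z$ with $\ov J$. The action of $\Gamma$ on $F^\perp/\Z F=\Lambda$ is the same for $Y_z$ as for $J$. Its action on the sections of $\ov Y_z$ is
\begin{equation}\label{eq:sections}
g*\sigma_\lambda=\sigma_{g\lambda+z_g}.
\end{equation}

Let $n$ be the order of the class of $z$ in $H^1(k,\Lambda)$. Choose $\nu\in\Lambda$ with $nz_g=g\nu-\nu$ for all $g\in\Gamma$.

\begin{lemma}\label{lem:maps}
The following formulas, in the group law of $E$, give rational maps defined over $k$:
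\begin{align*}
\mu&\colon Y_z\dashrightarrow J, & \mu(y)&=ny+\nu,\\
m_j&\colon Y_z\dashrightarrow Y_z, & m_j(y)&=y+j\mu(y)\qquad(j\geq0).
\end{align*}
They are regular on the generic fiber of $f$, and $\mu$ is dominant of degree $n^2$. In particular, if $Y_z$ is unirational, then so is $X$.
\end{lemma}

\begin{proof}
For $g\in\Gamma$ we have
\[
\mu(g*y)=n\,g(y)+nz_g+\nu=n\,g(y)+g\nu=g(\mu(y)).
\]
It follows that $m_j(g*y)=g(y)+z_g+j\,g(\mu(y))=g*m_j(y)$. So both maps descend to $k$. The other assertions hold because multiplication by $n$ on $E$ is an isogeny of degree $n^2$.
\end{proof}

\subsection{Classification of the twists}

\begin{lemma}\label{lem:contract}
Suppose that $\ov Y_z$ contains a $\Gamma$-stable set of $r\geq1$ pairwise disjoint $(-1)$-curves. Then $n$ divides $r$, and contracting these curves gives a del Pezzo surface $Z$ of degree $r$ over $k$.
\end{lemma}

\begin{proof}
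By Lemma \ref{lem:mw}, the curves are sections $\sigma_{\lambda_1},\dots,\sigma_{\lambda_r}$. Put $\lambda=\sum_i\lambda_i$. By \eqref{eq:sections}, we have $g\lambda+rz_g=\lambda$ for all $g$. So $rz$ is a coboundary, and $n\mid r$.

We have $K_Z^2=r$. The pullback of $-K_Z$ is $F+\sum_i\sigma_{\lambda_i}$. Let $D$ be an integral curve on $\ov Y_z$ that is not contracted. It meets $F$ and each $\sigma_{\lambda_i}$ nonnegatively. If $D\cdot F=0$, then $D$ is a whole fiber of $f$, and it meets each $\sigma_{\lambda_i}$. Thus $-K_Z$ is positive on every curve, and it is ample by the Nakai--Moishezon criterion.
\end{proof}

\begin{proposition}\label{prop:cases}
Suppose that the class of $z$ is nonzero. Then one of the following holds.
\begin{enumerate}
\item There is a birational morphism from $Y_z$ to a del Pezzo surface whose degree is divisible by $n$. In particular, this degree is at least 2.
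\item The surface $Y_z$ is a minimal conic bundle with eight singular geometric fibers, and $n=2$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $Y_z$ is not minimal, then Lemma \ref{lem:contract} gives (1). Suppose that it is minimal. Since $K_{Y_z}^2=0$, Theorem \ref{thm:isk} shows that it is a conic bundle with eight singular geometric fibers.

Let $C$ be the class of a geometric fiber of the conic bundle. By adjunction $C\cdot F=2$, so $C-2\sigma_0$ lies in $F^\perp$. Let $h\in\Lambda$ be its image. The class $C$ is $\Gamma$-invariant, so \eqref{eq:sections} gives $gh=h-2z_g$. Hence $n=2$.
\end{proof}

\section{Unirationality in case (2)}\label{sec:conic}

In this section, $Y=Y_z$ satisfies case (2) of Proposition \ref{prop:cases}, with conic bundle structure $\pi\colon Y\to B$. We keep the element $h\in\Lambda$ from the preceding proof.

Let $C$ be a smooth geometric fiber of $\pi$. The map $f|_C$ has degree 2, so $L=\ov k(C)$ is a quadratic extension of $K$. We call $C$ \textbf{separable} if $L/K$ is separable. The generic point of $C$ defines a point $P\in E(L)$. If $C$ is separable, let $P'$ be the conjugate of $P$ over $K$. Otherwise put $P'=P$. In both cases the definition of $h$ gives
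\begin{equation}\label{eq:trace}
P+P'=h.
\end{equation}

\subsection{The point attached to a conic}

\begin{lemma}\label{lem:insep}
At most two smooth geometric fibers of $\pi$ are inseparable. If $k$ has characteristic different from 2, there are none.
\end{lemma}

\begin{proof}
If $C$ is inseparable, then $2P=h$ by \eqref{eq:trace}. The generic point of $C$ is then a closed point of degree 2 of the $K$-scheme $[2]^{-1}(h)$. This scheme has degree 4 and does not depend on $C$. The second assertion is clear.
\end{proof}

\begin{lemma}\label{lem:odd}
We have $h\notin2\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $h=2\lambda$. Then $C-2\sigma_\lambda$ has image zero in $F^\perp/\Z F$, so $C\sim2\sigma_\lambda+aF$ for some $a\in\Z$. From $0=C^2=-4+4a$ we get $a=1$. Hence $C\cdot\sigma_\lambda=-1$, which is impossible because $C$ is nef.
\end{proof}

\begin{lemma}\label{lem:height}
If $C$ is separable, then the point $Q=P-P'\in E(L)$ has positive canonical height.
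\end{lemma}

\begin{proof}
We first show that $Q$ has infinite order. Suppose that it has order $N$, and note that its conjugate is $-Q$. If $N$ is even, then $(N/2)Q$ is a point of order 2 that equals its conjugate. This is impossible, since $E(K)\cong\Lambda$ is torsion-free. If $N$ is odd, then $NP=NP'$, so $NP\in\Lambda$. By \eqref{eq:trace} we have $Nh=2NP\in2\Lambda$, and hence $h\in2\Lambda$. This contradicts Lemma \ref{lem:odd}.

Next, $E_L$ is not the base change of an elliptic curve $E_0$ over $\ov k$. Otherwise, since $C$ is rational, we would have $E(L)=E_0(\ov k)$. All points of $E(L)$ would then have height zero, whereas the nonzero points of $\Lambda$ have positive height. On a nonconstant elliptic curve over a function field, the canonical height vanishes only at torsion points \cite[Chapter 6, Theorem 5.4]{Lang}. The lemma follows.
\end{proof}

\subsection{Construction of a rational multisection}

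\begin{proposition}\label{prop:conic}
Suppose that $\pi$ has a smooth separable fiber $C$ which is defined over $k$ and has a $k$-point. Then $Y$ is unirational.
\end{proposition}

\begin{proof}
We have $C\cong\PP^1_k$. For $j\geq0$, the map $m_j$ of Lemma \ref{lem:maps} is defined at the generic point of $C$. It therefore restricts to a $k$-morphism $\gamma_j\colon C\to Y$, which corresponds to the point
\[
P_j=(1+2j)P+j\nu\in E(L).
\]
Since $\nu\in E(K)$, the conjugate $P_j'$ satisfies $P_j-P_j'=(1+2j)Q$. Let $\hat h$ be the canonical height on $E(L)$. It is a nonnegative quadratic form, invariant under conjugation. Hence
\[
4\,\hat h(P_j)\ \geq\ \hat h(P_j-P_j')=(1+2j)^2\,\hat h(Q).
\]
By Lemma \ref{lem:height}, $\hat h(P_j)$ tends to infinity with $j$.

Identify $\ov B$ with $\PP^1$. The restriction of $\pi$ to $E_K$ is a morphism $E_K\to\PP^1_K$ of degree 2. Heights attached to two ample divisors on a curve are comparable, so there are constants $c,c'$ such that
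\[
\hat h(R)\leq c\deg\pi(R)+c'\qquad\text{for all }R\in E(L).
\]
Here $\deg\pi(R)$ is the degree of the map $\ov C\to\PP^1$ given by $\pi(R)\in\PP^1(L)$, which is the Weil height of that point. Taking $R=P_j$, we see that $\pi\circ\gamma_j$ is nonconstant for large $j$. Now apply Lemma \ref{lem:enriques}.
\end{proof}

\begin{corollary}\label{cor:dense}
Let $z$ be any cocycle whose class in $H^1(k,\Lambda)$ is nonzero. If $Y_z(k)$ is Zariski dense, then $X$ is unirational.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:maps}, it suffices to show that $Y_z$ is unirational. In case (1) of Proposition \ref{prop:cases}, this follows from Theorem \ref{thm:known}(b). In case (2), Lemma \ref{lem:insep} shows that only finitely many fibers of $\pi$ are singular or inseparable. Apply Proposition \ref{prop:conic} to the fiber through a rational point outside of them.
\end{proof}

\section{Del Pezzo surfaces over finite fields}\label{sec:finite}

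In this section $k=\F_q$. When $q$ is small, all fibers of $\pi$ above rational points may be singular or inseparable. We show that a different twist is then available.

\subsection{Twisting by a root}

\begin{lemma}\label{lem:root}
If $w\alpha=-\alpha$ for a root $\alpha\in\Lambda$, then $X$ is unirational.
\end{lemma}

\begin{proof}
Since $\alpha+w\alpha=0$, there is a continuous cocycle $z$ whose value at Frobenius is $\alpha$. By \eqref{eq:sections}, the Frobenius of $Y_z$ exchanges $\sigma_0$ and $\sigma_\alpha$. These sections are disjoint by Lemma \ref{lem:mw}(c). By Lemma \ref{lem:contract}, $Y_z$ contracts to a del Pezzo surface of degree 2. Apply Theorem \ref{thm:known}(a) and Lemma \ref{lem:maps}.
\end{proof}

\begin{lemma}\label{lem:small}
Suppose that $Y_z$ satisfies case (2) of Proposition \ref{prop:cases}, and that $w$ sends no root to its negative. Then $\pi$ has a smooth separable fiber above an $\F_q$-point.
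\end{lemma}

\begin{proof}
The base of $\pi$ has genus 0, so it is $\PP^1_{\F_q}$. Let $d_1,\dots,d_s$ be the degrees of the closed points below the singular fibers. Their sum is 8. Since $Y_z$ is minimal, the $2d_i$ components above the $i$-th point form a single Galois orbit, and $s$ is even \cite[Theorem 2.11]{Ryb}.

We claim that at most one $d_i$ equals 1. Otherwise, there are two singular fibers $A_1+A_1'$ and $A_2+A_2'$ such that Frobenius exchanges $A_i$ and $A_i'$. The class $A_1-A_2$ lies in $F^\perp$ and has square $-2$, so its image in $\Lambda$ is a root. Frobenius sends this class to $A_1'-A_2'\sim A_2-A_1$, contrary to the hypothesis.

Thus at least $q$ of the $q+1$ fibers above $\F_q$-points are smooth. By Lemma \ref{lem:insep}, one of them is separable, unless $q=2$ and exactly one $d_i$ equals 1.

In this remaining case, the other $d_i$ form a partition of 7 into an odd number of parts, each at least 2. The partition is therefore $(7)$ or $(2,2,3)$. The second is impossible, because $\PP^1_{\F_2}$ has only one closed point of degree 2. So the singular fibers lie above one point of degree 1 and one point of degree 7.

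The space $\Pic(\ov Y_z)\otimes\Q$ has a basis consisting of $F$, the fiber class of $\pi$, and the eight differences of the two components of a singular fiber. On the span of the differences above a point of degree $d$, Frobenius has characteristic polynomial $T^d+1$. Hence
\[
\chi_w(T)=(T+1)(T^7+1),
\]
and $-w\in W(E_8)$ has order 7.

The Sylow 7-subgroups of $W(E_8)$ have order 7. Choose a standard basis $e_0,e_1,\dots,e_8$ of $\Pic(\ov X)$, coming from a contraction to $\PP^2$. Then $\langle-w\rangle$ is conjugate to the group that permutes $e_1,\dots,e_7$ cyclically. That group fixes the root $3e_0-e_1-\dots-e_7-2e_8$. Hence $-w$ fixes a root, which again contradicts the hypothesis.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:root}, we may assume that $w$ sends no root to its negative. By \eqref{eq:br}, there is a cocycle $z$ with nonzero class in $H^1(k,\Lambda)$.

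In case (1) of Proposition \ref{prop:cases}, the surface $Y_z$ is unirational by Theorem \ref{thm:known}(a). In case (2), Lemma \ref{lem:small} gives a smooth separable fiber defined over $\F_q$. A conic over a finite field has a rational point, so $Y_z$ is unirational by Proposition \ref{prop:conic}. In both cases $X$ is unirational by Lemma \ref{lem:maps}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:types}]
The polynomial $\chi_w$ is a product of cyclotomic polynomials, so $\chi_w(1)\geq0$. If $\chi_w(1)=0$, apply Lemma \ref{lem:rank2}. If $\chi_w(1)>1$, apply \eqref{eq:order} and Theorem \ref{thm:main}. By Carter's classification \cite[Tables 3 and 11]{Car}, the classes of $W(E_8)$ with $\chi_w(1)=1$ are the nine classes in Table \ref{tab:nine}.
\end{proof}

\subsection{The nine remaining types}\label{sec:nine}
For the types in Table \ref{tab:nine}, the endomorphism $w-1$ of $\Lambda$ is invertible. Thus $H^1(k,\Lambda)=0$ and every twist $Y_z$ is isomorphic to $J$, so our construction gives no information over $\F_q$.

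Over $\F_{q^e}$, Frobenius acts as $w^e$. For the value of $e$ in the table, $w^e$ has an eigenvalue whose order is a power of a prime $\ell$. Then $\ell$ divides $\chi_{w^e}(1)$, and $X$ becomes unirational over $\F_{q^e}$ by Corollary \ref{cor:types}.

\section{Del Pezzo surfaces over other fields}\label{sec:other}

Let $k$ be a finite extension of $\Q_p$, with ring of integers $\mathcal O$. We say that $X$ has \textbf{good reduction} if it is the generic fiber of a smooth projective $\mathcal O$-scheme $\mathcal X$ whose special fiber is a del Pezzo surface. Specialization then identifies the geometric Picard groups of the two fibers, together with their $(-1)$-curves. In particular, inertia acts trivially on $\Lambda$, and Frobenius acts through the type of the special fiber.

\begin{lemma}\label{lem:padic}
If $X$ has good reduction, then $Y_z(k)\neq\emptyset$ for every cocycle $z$.
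\end{lemma}

\begin{proof}
Let $k^{\mathrm{nr}}$ be the maximal unramified extension of $k$, with ring of integers $\mathcal O^{\mathrm{nr}}$. The restriction of $z$ to inertia is a continuous homomorphism to the torsion-free discrete group $\Lambda$, so it is zero. Thus $z$ is a cocycle of $\Gal(k^{\mathrm{nr}}/k)$.

Choose $t\in\PP^1(k)=\PP^1(\mathcal O)$ such that $f^{-1}(t)$ is smooth. The corresponding anticanonical curve on $\mathcal X$ is a Weierstrass cubic over $\mathcal O$. Its smooth locus $\mathcal G$ is a smooth commutative group scheme with connected fibers.

A $(-1)$-curve on either fiber of $\mathcal X$ has intersection number 1 with an anticanonical curve, so it meets that curve in a smooth point. Hence $\sigma_\alpha(t)\in\mathcal G(\mathcal O^{\mathrm{nr}})$ for every root $\alpha$. The roots generate $\Lambda$, so evaluating $z$ at $t$ gives a cocycle with values in $\mathcal G(\mathcal O^{\mathrm{nr}})$. This cocycle defines a $\mathcal G$-torsor over $\mathcal O$, whose generic fiber is the fiber of $Y_z$ above $t$. The special fiber of the torsor has a rational point by Lang's theorem, and this point lifts by Hensel's lemma.
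\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:other}]
(i) By the implicit function theorem, a surface over $k$ with a rational point has a Zariski dense set of them. Let $w$ be the action of Frobenius on $\Lambda$. If $\chi_w(1)=0$, apply Lemma \ref{lem:rank2}. Otherwise $H^1(k,\Lambda)\cong\Lambda/(w-1)\Lambda$ is nonzero, and we conclude by Lemma \ref{lem:padic} and Corollary \ref{cor:dense}.

(ii) Here $\Br(k)=0$, so $H^1(k,\Lambda)\neq0$ by \eqref{eq:br}. Every geometrically rational surface over $k$ has a Zariski dense set of rational points \cite[IV.6.8 and IV.6.10]{Kol96}. Apply Corollary \ref{cor:dense}.

(iii) Choose $z$ with class of order $n=5$. Case (2) of Proposition \ref{prop:cases} is excluded, so $Y_z$ contracts to a del Pezzo surface of degree divisible by 5. This degree is at most 9, and is therefore equal to 5. Apply Theorem \ref{thm:known}(c) and Lemma \ref{lem:maps}.
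\end{proof}

\end{document}
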